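# Very general Calabi–Yau hypersurfaces of dimension at least three have no multiplicative Chow–Künneth decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Voisin's 2012 conjecture on the small diagonal of Calabi–Yau hypersurfaces in every dimension $n\ge3$. More generally, a very general hypersurface of degree at least 7 and dimension at least 2 has no multiplicative Chow–Künneth decomposition, even when it is Fano. In dimensions 2 and 3 we determine exactly for which degrees such a decomposition exists.

## 1. Introduction

We work over $\mathbb C$. Chow groups have rational coefficients.

Let $X$ be smooth and projective of dimension $n$, with small diagonal $\delta\in CH_n(X^3)$. A Chow–Künneth decomposition $\{\pi^i\}$ of $X$ is *multiplicative* (MCK) if $\pi^k\circ\delta\circ(\pi^i\otimes\pi^j)=0$ whenever $k\ne i+j$. This notion, due to Shen and Vial [SV], is the motivic form of Beauville's splitting property [Be].

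For a complete intersection with hyperplane class $h$, put
$$p=\Delta_X-\frac1{\deg X}\sum_{j=0}^n h^{n-j}\times h^j,\qquad \delta^{\rm pr}=(p\otimes p\otimes p)_*\delta .$$
The cycle $\delta^{\rm pr}$ is homologically trivial.

For a general hypersurface of degree $n+2$, Voisin [V1] proved a decomposition
$$\delta=\Delta_{12}\cdot o_3+\Delta_{13}\cdot o_2+\Delta_{23}\cdot o_1+Z+c\,\Gamma. \tag{1}$$
Here $o=h^n/\deg X$, the cycle $Z$ is restricted from $(\mathbb P^{n+1})^3$, $c\in\mathbb Q$, and $\Gamma=\bigcup\ell\times\ell\times\ell$, with $\ell$ running over the lines of $X$.

She conjectured that $\Gamma$ is also restricted from $(\mathbb P^{n+1})^3$ [V1, Conjecture 3.5]. This would give a *multiplicative decomposition isomorphism* for the universal family over a dense open set, that is, an isomorphism $R\pi_*\mathbb Q\simeq\bigoplus R^i\pi_*\mathbb Q[-i]$ compatible with cup product.

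### Previous results

MCK decompositions exist for K3 surfaces [BV, SV] and for cubic hypersurfaces [Di, FLV]. Fu [Fu] extended (1) to Calabi–Yau complete intersections.

The negative results for hypersurfaces that I know concern plane curves, through the Ceresa cycle, and very general surfaces of degree at least 7 [FLV]. Beauville [Be] constructed Fano and Calabi–Yau threefolds violating his splitting property, but they have Picard number at least 2.

### New results

**Theorem 1.** Let $X$ be a very general complete intersection of dimension $n\ge2$ and multidegree $\mathbf d=(d_1,\dots,d_r)$, where $r\geq1$ and all $d_i\ge2$. Put $d=\max d_i$. Assume one of the following:

1. $d\ge7$;
2. $d\ge5$ and $n\le6$;
3. $n=3$ and $\mathbf d\notin\{(2),(3),(2,2),(2,2,2)\}$.

Then $\delta^{\rm pr}\ne0$, and $X$ has no MCK decomposition. Moreover, the universal family has no multiplicative decomposition isomorphism over any dense Zariski open subset of its base.

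**Corollary 2.** Voisin's conjecture is false in every dimension $n\ge3$. In particular, the 2875 lines $\ell_i$ on a very general quintic threefold satisfy
$$\sum_i\left(\ell_i-\tfrac15h^2\right)^{\times3}\ne0\quad\text{in }CH_3(X^3).$$

*Proof.* The pair $(n,n+2)$ falls under case 1 or 2. Since $p$ kills all powers of $h$, (1) gives $c\,(p^{\otimes3})_*\Gamma=\delta^{\rm pr}\neq0$. On a quintic threefold, $p_*\ell=\ell-h^2/5$. ∎

Combining Theorem 1 with the known positive results gives the following.

**Corollary 3.** For $n\in\{2,3\}$, a very general hypersurface of dimension $n$ and degree $d$ has an MCK decomposition if and only if $d\le3$ or $(n,d)=(2,4)$. Fano hypersurfaces without an MCK decomposition exist in every dimension $n\ge3$.

The hypersurfaces not settled here are quartics with $n\ge4$, and quintics and sextics with $n\ge7$.

### Conflicting claims

Laterveer [La] states that quintic threefolds have an MCK decomposition. Xu [Xu] states this for all Fano and Calabi–Yau hypersurfaces and deduces Voisin's conjecture. **Theorem 1 contradicts both statements.** I do not use these papers, and I have not located the step at which their arguments fail. Remark 9 reduces the decisive computation for threefolds to a few lines, so that this case can be checked quickly.

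### Method

Beauville tests a conjectural splitting through the intersection identities it forces. He violates them by blowing up a curve whose normal bundle has a first Chern class not proportional to the hyperplane class [Be, Example 1.7].

A hypersurface of dimension at least 3 has no exceptional divisor to test. We show instead that *affine* hypersurfaces degenerate to open subsets of such blow-ups. A triple product of classes on the exceptional divisor then detects the Chern class of the normal bundle.

The use of degeneration is inspired by [V2], and detection by holomorphic forms by [Mu]. In higher dimensions we also use the inductive structure of Fermat varieties [SK, Sh].

## 2. An obstruction that specializes

Cohomology is Betti cohomology with complex coefficients unless stated otherwise.

A *family* is a holomorphic submersion $\pi:\mathcal U\to B$, not necessarily proper, over a smooth irreducible algebraic variety. All our families are algebraic except one in §7. A class on $\mathcal U$ or on $B$ is *generically zero* if it vanishes over a dense Zariski open subset of $B$. We shrink $B$ freely.

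**Lemma 4.** If $\alpha\in H^*(\mathcal U)$ is generically zero, so is its pullback under any base change $B'\to B$, with $B'$ smooth and irreducible. The converse holds if $B'\to B$ is dominant and generically finite.

*Proof.* First let $B'$ be a smooth divisor in $B$. Shrink $B$ around the generic point of $B'$ so that $B'$ is principal and $\alpha$ vanishes over $B\setminus B'$. Then $\alpha=i_*\beta$ for the inclusion $i:\mathcal U_{B'}\to\mathcal U$. The normal bundle is trivial, so $i^*\alpha=i^*i_*\beta=0$.

Induction along a flag treats a dense open subset of any subvariety of $B$. Apply this to the closure of the image of $B'$. The converse follows by taking the trace. ∎

Call a family of relative dimension $n$ *null* if the class of its relative small diagonal in $H^{4n}(\mathcal U\times_B\mathcal U\times_B\mathcal U)$ is generically zero. Open subfamilies and base changes of null families are null.

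Write $H_c^*(\mathcal U/B)=H^*(B,R\pi_!\mathbb C)$ for cohomology with supports proper over $B$. It has localization sequences, pullback under proper maps over $B$, and integration along the fibres $\pi_*$. For $x_i\in H^*_c(\mathcal U/B)$, put
$$\langle x_1,x_2,x_3\rangle=\pi_*(x_1x_2x_3)\in H^*(B).$$
This is the fibre integral of $(x_1\times x_2\times x_3)\cdot[\delta]$. Therefore **all triple products on a null family are generically zero.**

Let $P$ be the space of tuples $(f_1,\dots,f_r)$ of polynomials in $n+r$ variables with $\deg f_i\le d_i$. Let $\mathcal A\to P$ be the family whose fibre is the locus where all $f_i$ vanish and the $df_i$ are independent.

A family is *of type $\mathbf d$* if it is an open subset of a base change of $\mathcal A$. It is then also of any type obtained by increasing entries of $\mathbf d$ or by appending entries. To append an entry, add a variable and set it equal to zero.

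**Proposition 5.** Let $n\ge2$. If any of the three conclusions of Theorem 1 fails for $(n,\mathbf d)$, then every family of type $\mathbf d$ is null.

*Proof.* Let $\pi:\mathcal X\to B\subset P$ be the universal smooth projective family. We first show that the relative class $[\delta^{\rm pr}]$ is generically zero. By Lemma 4 we may make generically finite base changes.

A fibre whose coefficients are algebraically independent over $\mathbb Q$ is isomorphic, as a scheme, to the geometric generic fibre. If $\delta^{\rm pr}=0$ on such a fibre, the assertion follows by spreading out.

If such a fibre has an MCK decomposition, then so does the geometric generic fibre, since the Künneth condition can be read in étale cohomology. Spread out the projectors and their relations. Their action on $K=R\pi_*\mathbb Q$ gives a multiplicative decomposition isomorphism (compare [Vi]).

We may therefore assume $K=\bigoplus K^i$ multiplicatively, with $K^i\simeq R^i\pi_*\mathbb Q[-i]$. The next step is taken from [V1]. Since $R^1\pi_*\mathbb Q=0$, we can write $h=h'+\pi^*\kappa$, with $h'$ in the summand $K^2$. Multiplicativity gives $h'^{\,n+1}=0$, so
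$$\pi_*h^{n+1}=(n+1)(\deg X)\,\kappa .$$
The left side is a divisor class. After shrinking $B$, we thus have $h=h'$.

The trace $K\to\mathbb Q[-2n]$ vanishes on $K^i$ for $i<2n$, because negative Ext groups of sheaves vanish. Consequently the endomorphism
$$p(x)=x-\frac1{\deg X}\sum_j h^j\,\pi^*\pi_*(h^{n-j}x)$$
preserves every $K^i$. For $i\ne n$ it is zero on $R^i\pi_*\mathbb Q$ by the Lefschetz theorem, hence zero on $K^i$. So $p$ factors through $K^n$.

The triple product on $K^n$ lands in $K^{3n}=0$. The composite
$$K^{\otimes3}\xrightarrow{p^{\otimes3}}K^{\otimes3}\longrightarrow K\longrightarrow\mathbb Q[-2n]$$
therefore vanishes. Under relative Poincaré duality, this composite is $[\delta^{\rm pr}]$.

Now expand $p^{\otimes3}$. Each term of $\delta^{\rm pr}-\delta$ is either divisible by the hyperplane class of some factor or pulled back from an algebraic class of positive codimension on $B$. All these terms vanish after shrinking $B$ and removing the hyperplane at infinity from each factor. Hence $\mathcal A$ is null, and Lemma 4 concludes. ∎

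Applying Lemma 4 once more gives our criterion.

**Criterion 6.** Let $\mathcal V\to B\times\mathbb A^1$ be a family of relative dimension $n\ge2$ that is of type $\mathbf d$ over $B\times\mathbb G_m$. Suppose its restriction to $B\times\{0\}$ has a triple product that is not generically zero. Then all conclusions of Theorem 1 hold for $(n,\mathbf d)$.

## 3. The blow-up formula

Let $W\to B$ be a family and $L$ a line bundle on $W$. Let $F$ be a function on $W$ whose zero scheme $Y$ is a divisor smooth over $B$. Then
$$\mathcal U=\{(\alpha,\beta)\in L\oplus L^{-1}:\ \alpha\beta=F\}$$
is smooth over $B$.

Assume that $\mathbb G_m$ acts on $(W,L)$ over $B$, and that the subgroup $\mu_e$ preserves $F$. Then $\mu_e$ acts on $Y$ and $\mathcal U$. A subscript $\chi$ denotes the eigenspace of a character of $\mu_e$.

**Lemma 7.** For each nontrivial $\chi$ there is a map
$$H_c^k(Y/B)_\chi\to H_c^{k+2}(\mathcal U/B)_\chi,\qquad\gamma\mapsto\hat\gamma,$$
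with the following properties.

(a) For three eigenclasses with nontrivial characters,
$$\langle\hat\gamma_1,\hat\gamma_2,\hat\gamma_3\rangle=-\pi_{Y*}\bigl(\gamma_1\gamma_2\gamma_3\,c_1(L)\bigr).$$

(b) Let $\iota$ be an involution of $\mathcal U$ over $B$ that covers an involution of $W$, commutes with $\mu_e$, and exchanges $D=\{\alpha=0\}$ with $D'=\{\beta=0\}$. If $\iota^*\gamma=-\gamma$, then $\iota^*\hat\gamma=\hat\gamma$.

*Proof.* Let $T$ be the total space of $L$. Embed $Y$ in its zero section. The normal bundle is $\mathcal N=L|_Y\oplus\mathcal O_Y$.

Let $\hat T$ be the blow-up of $T$ along $Y$, with exceptional divisor $i:E\to\hat T$ and projection $\eta:E\to Y$. Let $W'\simeq W$ be the strict transform of the zero section. Setting $\beta=F/\alpha$ identifies $\mathcal U$ with $\hat T\setminus W'$.

The actions of $\mu_e$ on $W$ and on $\mathcal U\setminus D\simeq T\setminus W$ extend to a connected group acting over $B$. Hence
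$$H_c^*(W/B)_\chi=0,\qquad H_c^*((\mathcal U\setminus D)/B)_\chi=0. \tag{2}$$
The first equality gives $H_c^*(\mathcal U/B)_\chi\simeq H_c^*(\hat T/B)_\chi$. Define $\hat\gamma$ to correspond to $i_*\eta^*\gamma$.

Put $\xi=i^*[E]=c_1(\mathcal O_E(-1))$. Then $\eta_*\xi=-1$ and $\eta_*\xi^2=-c_1(\mathcal N)$. On $\hat T$ we have
$$\hat\gamma_1\hat\gamma_2\hat\gamma_3=i_*\bigl(\xi^2\,\eta^*(\gamma_1\gamma_2\gamma_3)\bigr),$$
which proves (a).

Both $D$ and $D'$ are line bundles over $Y$. Let $\sigma$ and $\sigma'$ denote restriction to them, followed by integration to $Y$. By (2) and the Thom isomorphism, $\sigma$ is injective on the $\chi$-eigenspace.

Since $D=E\setminus W'$, we have $\sigma\hat\gamma=-\gamma$. The divisor $D'$ is closed in $\hat T$ and meets $E$ transversally along its zero section, so $\sigma'\hat\gamma=\gamma$. Thus
$$\sigma(\iota^*\hat\gamma)=\iota^*\sigma'\hat\gamma=-\gamma=\sigma\hat\gamma,$$
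which proves (b). ∎

## 4. A nonzero triple product

### 4.1 Numerical data

Let $n\ge3$ and $m=n-2$. A *datum* consists of:

- monomials $M_1,\dots,M_{m-1},A$ in $z_1,\dots,z_{m-1}$, with the $M_j$ multiplicatively independent;
- an integer $e\ge2$, for which we put $M_m=z_m^e/A$;
- rational numbers $\theta_{ij}\in(0,1)$, for $1\le i\le3$ and $0\le j\le m$.

We require:

- **(D1)** for each $i$, the product $\prod_{j\ge1}M_j^{\theta_{ij}}$ has integer exponents;
- **(D2)** for each $i$, $\frac12+\sum_{j\ge0}\theta_{ij}$ is an integer;
- **(D3)** $\sum_i\theta_{i0}=\frac12$, and $\sum_i\theta_{ij}=1$ for $j\ge1$.

Put $k=\max(2,\deg M_1,\dots,\deg M_{m-1})$. The *degree* of the datum is $\max(2k+1,\ k+\deg A,\ e)$.

The following data have degree 5.

| $n$ | $M_1,\dots,M_m$ | rows $(\theta_{i0};\theta_{i1},\dots,\theta_{im})$ |
|---|---|---|
| 3 | $z_1^3$ | $\frac16(1;2)$ three times |
| 4 | $z_1^2,\ z_2^4/z_1$ | $\frac18(1;1,2),\ \frac18(1;1,2),\ \frac18(2;6,4)$ |
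| 5 | $z_1^2,\ z_2^2,\ z_3^5/(z_1z_2)$ | $\frac1{10}(2;2,7,4),\ \frac1{10}(2;7,2,4),\ \frac1{10}(1;1,1,2)$ |
| 6 | $z_1,\ z_2,\ z_3,\ z_4^3/(z_1z_2z_3)$ | $\frac16(1;2,2,2,2)$ three times |

Given a datum, insert three new variables before the last one. Take their cubes as new monomials, and set all new $\theta_{ij}$ equal to $1/3$. This preserves (D1)–(D3) and increases $n$ by 3. Starting from the table, we obtain **a datum of degree at most 7 for every $n\ge3$.**

Fix a datum, and let $\mathbb T$ be the torus with coordinates $z_j$. Choose a sufficiently divisible even integer $N$. Then all $N\theta_{ij}$ are integers, and there is an isogeny $\nu:\mathbb G_m^m\to\mathbb T$ with $M_j(\nu(\xi))=\xi_j^N$.

### 4.2 Fermat varieties

A Fermat variety here is a hypersurface $\sum\pm x_a^N=0$ in $\mathbb P^{l+1}$, with $l\ge0$. Let $\theta$ be a vector with $l+2$ entries in $\frac1N\mathbb Z\cap(0,1)$ and integral sum $|\theta|$. Let $V(\theta)$ be the part of the cohomology on which $\mu_N^{l+2}$ acts by $\prod\zeta_a^{N\theta_a}$. We use two standard facts [SK, Sh].

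**(F1)** $V(\theta)$ is a line in $H^l$, of Hodge type $(l+1-|\theta|,|\theta|-1)$, and is Poincaré dual to $V(1-\theta)$. It is identified with the same eigenspace in the compactly supported cohomology of the locus where all coordinates are nonzero.

**(F2)** Let $X_f,X_g$ be Fermat varieties in disjoint sets of variables. Let $J\to X_f\times X_g$ be the $\mathbb P^1$-bundle of joining lines. Pullback to $J$, followed by pushforward to $X_{f+g}$, defines an isomorphism
$$V(\theta)\otimes V(\theta')\to V(\theta,\theta'),\qquad x\otimes y\mapsto x*y .$$

An iterated join is induced in the same way by the projective bundle of linear spans.

### 4.3 The family

Let $\bar B$ be the product of the Fermat surface and the $m$ Fermat curves
$$t_{10}^N+t_{20}^N+t_{30}^N=t^N,\qquad t_{1j}^N+t_{2j}^N+t_{3j}^N=0\quad(1\le j\le m).$$
It has dimension $n$. Let $B$ be the open set where all coordinates are nonzero. Normalize $t=1$ and $t_{3j}=1$ for $j\ge1$. The functions $h_{ij}=t_{ij}^N$ satisfy
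$$\sum_i h_{i0}=1,\qquad \sum_i h_{ij}=0\quad(j\ge1).$$

On $B\times\mathbb A^3\times\mathbb T$, with coordinates $u_1,u_2,u_3$ on $\mathbb A^3$, put
$$G_i=u_i^2-h_{i0}-\sum_{1\le j<m}h_{ij}M_j,$$
$$g_1=u_1^2+u_2^2+u_3^2-1,\qquad g_2=G_1-h_{1m}G_3,\qquad F=A\,G_3-z_m^e .$$
Let $W=\{g_1=g_2=0\}$ and $Y=W\cap\{F=0\}$. Since $g_1=\sum G_i$,
$$Y=\Bigl\{u_i^2=h_{i0}+\sum_{j=1}^m h_{ij}M_j(z),\quad i=1,2,3\Bigr\}.$$

Any two of the $h_{i0}$ are étale coordinates on the open Fermat surface. Differentiating in $u$, $h_{10}$ and $h_{30}$ shows that the equations of $W$ and of $Y$ have independent differentials. After shrinking $B$, this also holds on every fibre.

On the quadric $g_1=0$, consider the form
$$Q(U,V)=aU^2+2bUV+cV^2,$$
$$a=u_1+\sqrt{-1}\,u_2,\qquad b=u_3,\qquad c=-u_1+\sqrt{-1}\,u_2 .$$
Its discriminant $b^2-ac$ equals 1. The proportional vectors $(1-b,a)$ and $(-c,1+b)$ span an isotropic line subbundle $L\subset\mathcal O^2$. Thus $(\mathcal O^2,Q)$ is isomorphic to $L\oplus L^{-1}$ with the form $\alpha\beta$.

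The coordinate $U$ vanishes on $L$ exactly along the reduced line
$$R=\{u_3=1,\ u_1=\sqrt{-1}\,u_2\},$$
so $L\simeq\mathcal O(-R)$.

Pull $L$ back to $W$, and let $\mathbb G_m$ scale $z_m$. We are now in the situation of §3, with
$$\mathcal U=\{Q(U,V)=F\}\subset W\times\mathbb A^2. \tag{3}$$

### 4.4 The classes

Let $\Phi=\{x_0^N+\dots+x_m^N=y^N\}$. Let $\Phi'$ be the open set where all $x_j\neq0$, and let $\Phi^\circ=\Phi'\cap\{y\neq0\}$. Choose
$$0\ne\bar\gamma_i\in V(\theta_{i0},\dots,\theta_{im},\tfrac12).$$
By (F1), we may regard $\bar\gamma_i$ as a compactly supported class on $\Phi^\circ$, and hence on $\Phi'$.

The map $(1:\xi:y)\mapsto(y^{N/2},\nu(\xi))$ exhibits
$$Z=\Bigl\{v^2=1+\sum_jM_j(z)\Bigr\}\subset\mathbb A^1\times\mathbb T$$
as the quotient of $\Phi'$ by $\mu_{N/2}\times\ker\nu$. By (D1), each $\bar\gamma_i$ is invariant under this group. It therefore descends to $H_c^m(Z)$.

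Define finite maps $Y\to B\times Z$ over $B$ by
$$(u,z)\longmapsto\bigl(u_i/t_{i0}^{N/2},\ \nu(t_{i1}/t_{i0},\dots,t_{im}/t_{i0})\cdot z\bigr).$$
Let $\gamma_i\in H^m_c(Y/B)$ be the pullback of $\bar\gamma_i$ under the $i$-th map.

The group $\mu_e$ acts on $\gamma_i$ by $\zeta\mapsto\zeta^{e\theta_{im}}$. This character is nontrivial because $0<\theta_{im}<1$. The involution $u\mapsto-u$ acts on $\gamma_i$ by $-1$.

**Proposition 8.** The class $I=\pi_{Y*}(\gamma_1\gamma_2\gamma_3\,c_1(L))\in H^n(B)$ is not generically zero.

*Proof.* **Step 1: pass to a cover.** Put $H_i=h_{i0}+\sum_{j\geq1}h_{ij}\xi_j^N$. The variety
$$\tilde Y=\{y_i^N=H_i,\ i=1,2,3\}\subset B\times\mathbb G_m^m\times\mathbb A^3$$
is a finite cover of $Y$, via $u_i=y_i^{N/2}$ and $z=\nu(\xi)$. On it, $\gamma_i$ becomes $\psi_i^*\bar\gamma_i$, where
$$\psi_i=(t_{i0}:t_{i1}\xi_1:\dots:t_{im}\xi_m:y_i)\in\Phi'.$$

Fix $\zeta$ with $\zeta^{N/2}=\sqrt{-1}$. The pullback of $R$ is the sum of the distinct translates of $\{y_1=\zeta y_2,\ y_3=1\}$ under $\mu_{N/2}^3$. This group fixes our three classes, so all translates contribute equally. The product of the classes has support, proper over $B$, in the locus $y_1y_2y_3\ne0$.

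Hence $I$ is a nonzero multiple of
$$I_{\mathcal C}=\pi_{\mathcal C*}\bigl(\psi_1^*\bar\gamma_1\cdot\psi_2^*\bar\gamma_2\cdot\psi_3^*\bar\gamma_3\bigr),$$
where
$$\mathcal C=\{H_2=\eta^N,\ H_3=1\}\subset B\times\mathbb G_m^{m}\times\mathbb G_m,\qquad (y_1,y_2,y_3)=(\zeta\eta,\eta,1).$$
The two equations of $\mathcal C$ have independent differentials, as one sees by varying $h_{20}$ and $h_{30}$.

**Step 2: extend $I_{\mathcal C}$ to $\bar B$.** Consider the Fermat variety
$$\Psi=\Bigl\{\sum_{i=1}^3\bigl(x_{i0}^N+\dots+x_{im}^N-y_i^N\bigr)=0\Bigr\}.$$
Let $\Theta$ assign $\theta_{ij}$ to $x_{ij}$ and $\frac12$ to each $y_i$. We partition the coordinates in two ways.

The partition into the three rows, indexed by $i$, gives a $\mathbb P^2$-bundle $J\to\Phi^3$ mapping to $\Psi$. By (F2), the class
$$\rho=\bar\gamma_1*\bar\gamma_2*\bar\gamma_3$$
generates $V(\Theta)$.

The second partition has blocks
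$$\{x_{10},x_{20},x_{30},y_3\},\qquad\{x_{1j},x_{2j},x_{3j}\}\ (1\le j\le m),\qquad\{y_1,y_2\}.$$
The Fermat varieties of all blocks but the last are the factors of $\bar B$. In the last one choose the point $(\zeta:1)$. Taking spans gives a $\mathbb P^{m+1}$-bundle $r:J'\to\bar B$ and a map $q:J'\to\Psi$. Over $B$, this map is
$$x_{ij}=t_{ij}\xi_j\quad(0\le j\le m),\qquad(y_1,y_2,y_3)=(\zeta\eta,\eta,\xi_0).$$

Put $\bar I=r_*q^*\rho\in H^n(\bar B)$. It is the image of $\bar\gamma_1\times\bar\gamma_2\times\bar\gamma_3$ under the composite of the correspondences $J$ and $J'$. To compute $\bar I|_B$, we need this composite only over $(\Phi^\circ)^3\times B$.

Consider a point of $J\times_\Psi J'$ above that set. Its first row is either zero or has all entries nonzero. That row involves all of $\xi_0,\dots,\xi_m,\eta$, so it cannot be zero. Thus all coordinates are nonzero, and we may set $\xi_0=1$.

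On this locus, $J$ is the subvariety of $\Psi$ cut out by the Fermat equations of rows 2 and 3. These pull back to $H_2=\eta^N$ and $H_3=1$. The intersection is therefore transverse and equals $\mathcal C$. Hence $\bar I|_B=I_{\mathcal C}$.

**Step 3: $\bar I$ has a nonzero $(n,0)$-component.** By (D3), the entries of $\Theta$ sum to 1 on every block of the second partition. By (F1), the corresponding eigenlines on the factors of $\bar B$ are spanned by holomorphic forms $\omega_0,\dots,\omega_m$ of top degree. Put $\omega=\omega_0\times\dots\times\omega_m$. Then
$$\int_{\bar B}\bar I\cdot\bar\omega=\pm\int_\Psi\rho\cdot\bigl(\bar\omega_0*\dots*\bar\omega_m*[(\zeta:1)]\bigr).$$

The class of a point on the zero-dimensional Fermat variety has a nonzero component in $V(\frac12,\frac12)$. By (F2), the join on the right has a nonzero component in $V(1-\Theta)$. By (F1), the integral is nonzero. Since $\bar\omega$ has type $(0,n)$, we get $\bar I^{n,0}\ne0$.

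A class on a smooth projective variety that vanishes on a dense Zariski open set is a sum of Gysin images from resolutions of divisors [De, §8.2]. Such a class has no $(n,0)$-component. So $I$ is not generically zero. ∎

**Remark 9 (threefolds).** For $n=3$, Steps 2 and 3 can be replaced by a direct computation. Here $Z$ is an open subset of the elliptic curve $v^2=1+z^3$, and each $\bar\gamma_i$ is a multiple of $[dz/v]$.

The divisor $R$ meets a general fibre of $Y$ in six points, with $z^3=s:=1-h_{30}$. They are permuted transitively by $\mu_3$ and by $(u_1,u_2)\mapsto(-u_1,-u_2)$. Both preserve the product of the three forms.

Thus $I$ is represented by a nonzero multiple of the pullback of $(dz/v)^{\times3}$ under the multivalued map $B\to Z^3$ given by any one of these points. The cubes of its three $z$-coordinates are
$$X_1=\frac{h_{11}s}{h_{10}},\qquad X_2=\frac{h_{21}s}{h_{20}},\qquad X_3=\frac{s}{h_{30}}.$$
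The function $X_3$ determines $s$. The equations $h_{10}+h_{20}=s$ and $X_1h_{10}+X_2h_{20}=-s$ then determine all $h_{ij}$. So the map is dominant, and $I$ is the class of a nonzero holomorphic 3-form on $\bar B$.

## 5. Cases 1 and 2 for $n\ge3$

Take a datum of degree $d_0$. Over $B\times\mathbb A^1$, with coordinate $\varepsilon$ on $\mathbb A^1$, consider the equations
$$g_1=\varepsilon U,\qquad g_2=\varepsilon V,\qquad Q(U,V)=F$$
in $(u,z,U,V)\in\mathbb A^3\times\mathbb T\times\mathbb A^2$. Let $\mathcal V$ be the locus where they hold and have independent differentials along the fibres.

At $\varepsilon=0$, this is the family $\mathcal U$ of (3). By Lemma 7(a) and Proposition 8, it has a triple product that is not generically zero.

For $\varepsilon\ne0$, eliminating $U$ and $V$ identifies $\mathcal V$ with an open subset of the hypersurface
$$a\,g_1^2+2b\,g_1g_2+c\,g_2^2=\varepsilon^2F\qquad\text{in }\mathbb A^{m+3}=\mathbb A^{n+1}.$$
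Here $a,b,c$ are linear, $\deg g_1=2$, $\deg g_2\le k$, and $\deg F\le\max(k+\deg A,e)$. The equation therefore has degree at most $d_0$.

Criterion 6 applies whenever $d\ge d_0$. The data of §4.1 give cases 1 and 2 for $n\ge3$.

## 6. Case 3

Use the datum for $n=3$, and write $z=z_1$. Then $W=W_0\times\mathbb G_m$ and $F=s-z^3$, where now $s$ denotes the function $G_3$ on $W_0$.

We work over $\overline{\mathbb C(B)}$ and then spread out over a generically finite cover of $B$. By Lemma 4, Proposition 8 remains true on that cover.

The curve $W_0$ is a smooth intersection of two diagonal quadrics in $\mathbb P^3$, with its four points at infinity removed. These are the fixed points of $u\mapsto-u$. Taking one of them as origin, we get
$$W_0=\{w^2=f(x),\ w\ne0\},$$
where $f$ is a separable cubic and the involution is $w\mapsto-w$.

The function $s$ is invariant and has double poles at the four removed points. So $s=s_0(x)/f(x)$, with $\deg s_0\le4$.

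By Proposition 8, $L$ is nontrivial on $W_0$. Hence $L\simeq\mathcal O(-P)$ for some point $P=(x_0,-w_0)$ with $w_0\ne0$. Put
$$Q'(U,V)=(x-x_0)U^2+2w_0UV+c'(x)V^2,\qquad c'=\frac{w_0^2-f(x)}{x-x_0}.$$
The polynomial $c'$ is quadratic. The discriminant of $Q'$ is $w^2$, a unit on $W_0$.

The proportional vectors $(w-w_0,\,x-x_0)$ and $(-c',\,w+w_0)$ span an isotropic line bundle, on which $V$ has a simple zero at $P$ and no other zero. Thus $Q'$ is again the hyperbolic form on $L\oplus L^{-1}$, and
$$\mathcal U\simeq\{Q'(U,V)=s-z^3\}\subset W\times\mathbb A^2,$$
equivariantly for $\mu_3$.

In this model, $\iota:w\mapsto-w$ acts freely and exchanges the two isotropic lines. Since $\iota^*\gamma_i=-\gamma_i$, Lemma 7(b) shows that the $\hat\gamma_i$ descend to $\mathcal U/\iota$. Their triple product there is $-I/2$, which is not generically zero.

It remains to find equations of low degree for $\mathcal U/\iota$. By interpolation at the three roots of $f$, choose $\lambda(x)$ of degree at most 2 with
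$$(x-x_0)\lambda^2\equiv-s_0\pmod f .$$
Then $\varphi=-(s_0+(x-x_0)\lambda^2)/f$ is a polynomial of degree at most 2. Completing the square gives
$$Q'\Bigl(U+\frac{w_0\lambda}f,\ V-\frac{(x-x_0)\lambda}f\Bigr)-s=Q'(U,V)+2\lambda V+\varphi .$$
So $\mathcal U/\iota$ is the open subset $zf(x)\ne0$ of the quartic
$$(x-x_0)U^2+2w_0UV+c'(x)V^2+2\lambda(x)V+\varphi(x)+z^3=0$$
in $\mathbb A^4$. It is therefore of type $(4)$.

The only monomials of degree greater than 2 in this equation are $x^2V^2$, $xV^2$, $x^2V$, $xU^2$ and $z^3$. Adjoining the variable $xV$ shows that the family is of type $(2,3)$. Adjoining also $U^2$ and $z^2$ shows that it is of type $(2,2,2,2)$.

Every multidegree in case 3 is obtained from one of these three by increasing or appending entries. Criterion 6, applied to $(\mathcal U/\iota)\times\mathbb A^1$, proves case 3.

## 7. Surfaces

It suffices to treat $\mathbf d=(5)$. The smooth affine surface
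$$Z=\{xv^2=x^5+y^5+1\}$$
is birational to the double plane branched along a smooth quintic and a transverse line, hence to a K3 surface. Let $\omega\neq0$ be a holomorphic 2-form on a smooth compactification. Its class vanishes on the boundary curve, so it lifts to some $\gamma\in H_c^2(Z)$.

Take $P\in Z$ with $xv\ne0$. Let $G(x,y)$ be a general quadratic polynomial such that $g=v-G$ vanishes to order 2 at $P$ on $Z$. Then $g$ has a nondegenerate critical point at $P$. The curve $g=0$ is smooth elsewhere by Bertini's theorem, since $P$ is the only base point of this linear system.

Let $B$ be a smooth irreducible variety parametrizing general pairs $(P,G)$, together with an ordering of the two branches of $g=0$ at $P$. The map $P:B\to Z$ is dominant.

Over $B\times\mathbb A^1$, consider the surfaces $w^2-\varepsilon^2=g$ in $Z\times\mathbb A^1$. Eliminating $v$ gives the affine quintics
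$$x\,(w^2-\varepsilon^2+G)^2=x^5+y^5+1 .$$

Near the section of nodes $\{(P,0)\}$ over $\varepsilon=0$, the equation is analytically $(w-\varepsilon)(w+\varepsilon)=g'g''$, with the two factors ordered. Blow up the local divisor $\{w=\varepsilon,\ g'=0\}$; this is Atiyah's simultaneous resolution. Remove any remaining critical points of the projection, all of which have $\varepsilon\neq0$.

We obtain a family that is of type $(5)$ for $\varepsilon\ne0$. At $\varepsilon=0$ it is the family of minimal resolutions of $w^2=g$, which is proper over $B\times Z$.

Let $E$ be the family of exceptional $(-2)$-curves. It is proper over $B$, and its map to $Z$ factors through $P$. Hence
$$\langle[E],[E],\gamma\rangle=-2\,P^*[\omega].$$
This is the class of a nonzero holomorphic 2-form on a smooth compactification of $B$, so it is not generically zero. Criterion 6 completes the proof of Theorem 1. ∎

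## References

- [Be] A. Beauville, *On the splitting of the Bloch–Beilinson filtration*, London Math. Soc. Lecture Note Ser. 344 (2007), 38–53. Numbering follows the 2004 preprint.
- [BV] A. Beauville, C. Voisin, *On the Chow ring of a K3 surface*, J. Algebraic Geom. 13 (2004), 417–426.
- [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [Di] H. Diaz, *The Chow ring of a cubic hypersurface*, Int. Math. Res. Not. (2021).
- [Fu] L. Fu, *Decomposition of small diagonals and Chow rings of hypersurfaces and Calabi–Yau complete intersections*, Adv. Math. 244 (2013).
- [FLV] L. Fu, R. Laterveer, C. Vial, *Multiplicative Chow–Künneth decompositions and varieties of cohomological K3 type*, Ann. Mat. Pura Appl. 200 (2021), 2085–2126.
- [La] R. Laterveer, *Questions on the Chow ring of complete intersections*, J. Math. Soc. Japan, online article JMSJ9456.
- [Mu] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969).
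- [SV] M. Shen, C. Vial, *The Fourier transform for certain hyperKähler fourfolds*, Mem. Amer. Math. Soc. 240 (2016).
- [Sh] T. Shioda, *The Hodge conjecture for Fermat varieties*, Math. Ann. 245 (1979), Theorems I and II.
- [SK] T. Shioda, T. Katsura, *On Fermat varieties*, Tôhoku Math. J. 31 (1979).
- [Vi] C. Vial, *On the motive of some hyperKähler varieties*, J. Reine Angew. Math. 725 (2017).
- [V1] C. Voisin, *Chow rings and decomposition theorems for families of K3 surfaces and Calabi–Yau hypersurfaces*, Geom. Topol. 16 (2012), 433–473.
- [V2] C. Voisin, *Unirational threefolds with no universal codimension 2 cycle*, Invent. Math. 201 (2015).
- [Xu] Z. Xu, *Motivic multiplicativity of complete intersections*, arXiv:2511.01362, version dated July 30, 2026.
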